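\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Lg}{\mathfrak g}
\newcommand{\Lb}{\mathfrak b}
\newcommand{\Ln}{\mathfrak n}
\newcommand{\Lt}{\mathfrak t}
\newcommand{\LB}{\mathfrak B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sz}{\mathsf z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Simultaneous resolution in small characteristic]{Simultaneous resolution of rational double points in small characteristic}
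\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorem of Grothendieck and Brieskorn on simultaneous resolution to bad characteristic. For every rational double point over an algebraically closed field $k$ of characteristic $p>0$, we construct the semiuniversal deformation over $W(k)$ of its minimal resolution from the simple group of the same type. It is a subregular slice in an explicit deformation of the Grothendieck resolution; for two singularities of type $E_8$ in characteristic $2$ the projection of the slice is modified. In type $E$ the additional moduli are those of a formal group: in small height the base is $\Hom(Q,F)$, where $Q$ is the root lattice and $F$ is the universal Lubin--Tate group. In height one we deduce that Steinberg's adjoint quotient gives the semiuniversal deformation of the subregular unipotent singularity at every bad prime not dividing the order of the center, in particular for $E_8$ in characteristic $2$, $3$ and $5$.
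\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a simple algebraic group of type $\Delta=A_r$, $D_r$ or $E_r$ over an algebraically closed field $k$ of characteristic $p$. Let $T\subset B$ be a maximal torus and a Borel subgroup, and let $\Lt\subset\Lb\subset\Lg$ be the Lie algebras. After the work of Xue \cite{X}, the nilpotent orbits in $\Lg$ and $\Lg^*$ and their closure order are known for all $p$. Much less is known, for small $p$, about the geometry transverse to these orbits. The first case is the subregular orbit. In characteristic $0$, Grothendieck conjectured and Brieskorn \cite{B} proved that the adjoint quotient, restricted to a slice at this orbit, is the semiuniversal deformation of the rational double point of type $\Delta$. The corresponding slice of the Grothendieck resolution $G\times^B\Lb\to\Lt$ is the semiuniversal deformation of the minimal resolution.

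This was extended to large $p$ by Slodowy \cite{Sl} and to good $p$ by Shepherd-Barron \cite{SB1}; see \cite{K} for mixed characteristic. For bad $p$ there are several rational double points $\Delta^0,\dots,\Delta^m$ of type $\Delta$ \cite{A3}, and their resolutions have up to $r+m$ moduli \cite{Hi}. So a family over $\Lt$ is too small. Grojnowski and Shepherd-Barron \cite{GS} identified the singularity of the unipotent variety of $E_8$ for bad $p$. Shepherd-Barron \cite{SB2} proved, without using $G$, that Artin's simultaneous resolution \cite{A2} is a Galois covering with the Weyl group as its group.

In this paper we show that the deformation theory is governed by $G$ for all $p$, and over the Witt ring $W(k)$. We deform the action of $B$ on $\Lb$ nonlinearly. In type $E$ we replace $\Lb$ by the space of homomorphisms to $B$ from the Cartier dual of a one-dimensional formal group. In type $D$, for $p=2$, we deform the equation of the orthogonal Lie algebra. Theorem \ref{main} says that a subregular slice of the resulting Grothendieck resolution is versal at every point, and that it contains the semiuniversal deformation of the resolution of each $\Delta^c$.

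Two consequences concern type $E$. First, the deformation space of the resolution of $\Delta^{m+1-h}$, for $1\le h\le\min(m,3)$, is $\Hom(Q,F)$, where $Q$ is the root lattice and $F$ is the universal deformation of a formal group of height $h$ (Corollary \ref{LT}). For example, $E_8^4,E_8^3,E_8^2$ in characteristic $2$ correspond to heights $1,2,3$. Second, Grothendieck's conjecture holds as originally stated, for the simply connected group, whenever $p$ is bad and prime to the order of the center (Theorem \ref{group}). For the other bad primes it fails for reasons of dimension.

There are two limitations. For $E_8^0$ and $E_8^1$ in characteristic $2$, one parameter is obtained by changing the projection of the slice; we do not obtain it from a $G$-equivariant family. We also do not treat groups which are not simply laced.

The main step is an isomorphism between the tangent space to the deformations of the resolution of $\Delta^0$ and $\Ln/[e,\Ln]$, where $\Ln$ is the nilradical of $\Lb$ and $e$ is regular nilpotent. Under it, our new parameters correspond to the Bocksteins of powers of $e$. Several ingredients have precedents. Cohomology of root line bundles on surfaces was compared with Lie brackets by Derenthal and Hoffmann \cite{DH}. Bocksteins of $p$-th powers account for torsion in Schedler's work on preprojective algebras \cite{Sc}. Maps from the classifying stack of a Cartier dual are studied in \cite{MRT}, and elliptic Grothendieck resolutions in \cite{GS}. Matsumoto \cite{M} related the index $c$ to heights of K3 surfaces.

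Section \ref{sec-rec} collects the known results that we use. The deformed Grothendieck resolutions are constructed in Section \ref{sec-fam} and their slices in Section \ref{sec-slice}. In Section \ref{sec-ks} we compute the Kodaira--Spencer map. The main theorem is proved in Section \ref{sec-main} and applied to the unipotent variety in Section \ref{sec-group}.

\section{Notations and recollections}\label{sec-rec}
\subsection{Groups}
From now on $p>0$, $\Lambda=W(k)$, and $G$ is split adjoint of type $\Delta$ over $\Lambda$. We write $B=TU$ and $\Ln=\operatorname{Lie}U$. Let $\Pi$ be the set of simple roots, $\theta$ the highest root, $N$ the number of positive roots, and $W$ the Weyl group. Fix a Chevalley basis $\{e_\gamma\}$ of $\Ln$, with coordinates $x_\gamma$. Let $\Ln_j$ be the span of the $e_\gamma$ of height $j$, and put $e=\sum_{\alpha\in\Pi}e_\alpha$. For $\alpha\in\Pi$, let $P_\alpha$ be the minimal parabolic subgroup and $u_\alpha:U\to\mathbb G_a$ the homomorphism given by the $\alpha$-coordinate. The word \emph{weight}, used alone, refers to an action of $\Gm$.

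\subsection{Rational double points}\label{rdp}
We attach to $(\Delta,p)$ integers $q_1<\dots<q_m$ as in Table \ref{tab}, and put $d_i=q_i-1$. If $(\Delta,p)$ is not in the table, then $m=0$ and there is only one rational double point $\Delta^0$ of type $\Delta$. Otherwise, by \cite{A3}, there are exactly $m+1$ up to formal isomorphism:
\[
\Delta^0:\ f_0=0,\qquad\quad \Delta^{m+1-h}:\ f_0+\mu_h=0\quad(1\le h\le m).
\]

\begin{table}[ht]
\centering\small
\begin{tabular}{cclcll}
\hline
$\Delta$&$p$&$f_0$&weights of $\sx,\sy,\sz$&$q_i$&$\mu_i$\\
\hline
$D_{2n}$&2&$\sz^2+\sx^2\sy+\sx\sy^n$&$2n-2,\,2,\,2n-1$&$2i\ (1\le i<n)$&$\sx\sy^i\sz$\\
$D_{2n+1}$&2&$\sz^2+\sx^2\sy+\sy^n\sz$&$2n-1,\,2,\,2n$&$2i\ (1\le i<n)$&$\sx\sy^i\sz$\\
$E_6$&2&$\sz^2+\sx^3+\sy^2\sz$&$4,3,6$&$2$&$\sx\sy\sz$\\
$E_7$&2&$\sz^2+\sx^3+\sx\sy^3$&$6,4,9$&$2,4,8$&$\sx\sy\sz,\ \sy^3\sz,\ \sx^2\sy\sz$\\
$E_8$&2&$\sz^2+\sx^3+\sy^5$&$10,6,15$&$2,4,8,14$&$\sx\sy\sz,\ \sy^3\sz,\ \sx\sy^2\sz,\ \sx\sy^3\sz$\\
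$E_6$&3&$\sz^2+\sx^3+\sy^4$&$4,3,6$&$3$&$\sx^2\sy^2$\\
$E_7$&3&$\sz^2+\sx^3+\sx\sy^3$&$6,4,9$&$3$&$\sx^2\sy^2$\\
$E_8$&3&$\sz^2+\sx^3+\sy^5$&$10,6,15$&$3,9$&$\sx^2\sy^2,\ \sx^2\sy^3$\\
$E_8$&5&$\sz^2+\sx^3+\sy^5$&$10,6,15$&$5$&$\sx\sy^4$\\
\hline
\end{tabular}
\medskip
\caption{Rational double points in bad characteristic.}\label{tab}
\end{table}

Let $w_0$ be the weight of $f_0$, and let $T^1=k[\sx,\sy,\sz]/(f_0,\partial f_0)$ be the space of first order deformations of $\Delta^0$. Inspection of the table gives:

\smallskip
(a) \emph{$\mu_i$ has weight $w_0+d_i$, and the $\mu_i$ form a basis of the part of $T^1$ spanned by the monomials of weight $>w_0$.}

\subsection{Deformations of the resolution}\label{def}
Let $X$ be the minimal resolution of a complete rational double point, with exceptional curve $C$ and tangent sheaf $\Theta_X$. We identify $X$ with its completion along $C$ when convenient. By Artin's contraction theorem \cite[\S6]{A1}, every smooth formal surface supported on a configuration of $(-2)$-curves of type $\Delta$ arises in this way.

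Deformations of $X$ are taken over Artinian local $\Lambda$-algebras with residue field $k$. Coherent sheaves on $X$ have no $H^2$. A formal deformation over a power series ring over $\Lambda$ is versal (resp.\ semiuniversal) if and only if its Kodaira--Spencer map to $H^1(X,\Theta_X)$ is surjective (resp.\ bijective).

For the singularity $\Delta^c$, Hirokado \cite{Hi} proved that $H^1(X,\Theta_X(-\log C))$ has dimension $m-c$; see also \cite[\S6]{LMM}. Adding the contributions of the $r$ normal bundles $\cO(-2)$, we get:

\smallskip
(a) \emph{if $X$ resolves $\Delta^c$, then $\dim H^1(X,\Theta_X)=r+m-c$.}

\subsection{The regular nilpotent element}\label{reg}
Springer \cite[\S2]{Sp} computed the elementary divisors of $\ad e$. Over $\Lambda$ his result reads as follows.

\smallskip
(a) \emph{For $j\ge1$, the cokernel of $\ad e:\Ln_j\to\Ln_{j+1}$ is isomorphic to $k$ if $j$ is one of the $q_i$, and is zero otherwise.}
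\smallskip

No $q_i$ is an exponent of $W$, so $\ad e$ is injective on $\Ln_{q_i}$. We also need:

\smallskip
(b) \emph{If $\Delta$ is of type $E$ and $q=q_i\ne14$, then $q$ is a power of $p$ and $e^{[q]}\ne0$ in $\Ln\otimes k$.}
\smallskip

For $q\le5$, project to a Levi subalgebra of type $A_q$. In the minuscule module of $E_7$, the operator $e^8$ sends a lowest weight vector to a sum of two weight vectors with coefficients $5$ and $2$; these numbers count paths in the weight diagram. This settles $q=8$ for $E_7$, and hence for $E_8$. In the Lie algebra $E_8$, the vector $[e,e_{-\theta}]$ is a lowest weight vector of a copy of that module. So $(\ad e)^9e_{-\theta}$ is nonzero modulo $3$, which settles $q=9$.

\section{Deformations of the Grothendieck resolution}\label{sec-fam}
\subsection{}\label{symbol}
Consider a first order deformation of the action of $B$ on $\Ln$ in which the action of $T$ is unchanged. It has the form
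\[
u*x=\Ad(u)x+\epsilon\,c(u,x)\qquad(u\in U),
\]
where $c$ is $T$-equivariant and $c(1,x)=0$. Suppose that $c$ is homogeneous of degree $q\ge0$ in $x$. Then it takes values in $\Ln_{\ge q+1}$. Its component in $\Ln_{q+1}$ is $\sum_{\alpha\in\Pi}u_\alpha c_\alpha(x)$, where the $c_\alpha$ involve only the coordinates $x_\beta$ with $\beta\in\Pi$. We call $\sum c_\alpha(e)\in\Ln_{q+1}$ the \emph{symbol} of the deformation. It is the derivative of $u\mapsto c(u,e)$ at $1$ in the direction $e$.

Let $m'=3$ if $(\Delta,p)=(E_8,2)$, and $m'=m$ otherwise. Put
\[
R=\Lambda[v_1,\dots,v_{m'}],\qquad \cT=\Spf R[[\tau_\alpha:\alpha\in\Pi]],
\]
with the $\tau$-adic topology. We give $v_i$ weight $-d_i$, and $\tau_\alpha$ and $x_\gamma$ weight $1$.

\begin{proposition}\label{fam}
There is an action of $B$ on $\LB=\cT\times\Ln$ over $\cT$, commuting with $\Gm$, with the following properties.
\begin{enumerate}
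\item[(i)] $T$ acts by $\Ad$. For $v=0$, $\LB$ is the completion of $\Lb$ along $\Ln$ with the adjoint action.
\item[(ii)] For $\alpha\in\Pi$, the action of $B\times\Gm$ on $\{\tau=0,\ x_\alpha=0\}$ extends to $P_\alpha\times\Gm$.
\item[(iii)] At $v=\tau=0$, the symbol in the direction $\tau_\alpha$ is $-e_\alpha$, and the symbol in the direction $v_i$ generates $\Ln_{q_i+1}/[e,\Ln_{q_i}]$.
\end{enumerate}
\end{proposition}

We construct $\LB$ and prove (i) and (ii) in Subsections \ref{formal} and \ref{orth}. Part (iii) is proved in Subsection \ref{bock}.

\subsection{}\label{formal}
Suppose that $(\Delta,p)\ne(D_r,2)$. Then $q_i=p^i$ for $i\le m'$. Let $F$ be the $p$-typical formal group law over $R$ with Hazewinkel parameters $v_1,\dots,v_{m'},0,0,\dots$ (see \cite{Ha}). It is homogeneous, with its variables of weight $1$, and its logarithm satisfies
\[
\ell(t)\equiv t+\sum_i v_it^{q_i}/p\pmod{(v)^2}.
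\]

Let $H$ be the Cartier dual of $F$, that is, the spectrum of the continuous dual of the Hopf algebra $R[[t]]$. A representation of $H$ over an $R$-algebra is a module $L$ with a locally nilpotent endomorphism $t$. Its Hochschild cohomology is that of the complex $L\xrightarrow{t}L$. In particular $H^2(H,L)=0$. The $1$-cocycles are the ways of extending $t$ to the direct sum of $L$ and a trivial quotient of rank one, so they form a copy of $L$.

Characters of $H$ are points of $F$. Hence $\Hom(H,T)=\Hom(Q,F)=\cT$. Define
\[
\LB=\Hom(H,B)\longrightarrow\cT,
\]
with $B$ acting by conjugation and $\Gm$ through the grading of $F$.

Filter $U$ by height. The map $B/U_{>j}\to B/U_{\ge j}$ has kernel $\Ln_j$ and has a section as a map of schemes. By the above, a homomorphism $H\to B/U_{\ge j}$ over an affine base lifts to $B/U_{>j}$, and its lifts form a torsor under $\Ln_j$. So $\LB\to\cT$ is a tower of torsors under vector groups. As $T\times\Gm$ is linearly reductive, we may trivialize them equivariantly. This gives $\LB\cong\cT\times\Ln$.

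For $v=0$ the element $t$ is primitive, so it lies in $\operatorname{Lie}H$. The map $\rho\mapsto d\rho(t)$ to the completion of $\Lb$ is an isomorphism on each step of the tower, which proves (i). The locus in (ii) is the scheme of homomorphisms from $H$ to the unipotent radical of $P_\alpha$, which proves (ii).

\subsection{}\label{orth}
Suppose that $\Delta=D_r$ and $p=2$. Write $i'=2r+1-i$. Give $V=\Lambda^{2r}$ the quadratic form $\mathsf q(y)=\sum_{i\le r}y_iy_{i'}$, with polar form $\langle\,,\rangle$. Let $\LB$ consist of the pairs $(z,v_0)$, where $z$ is an upper triangular matrix with nilpotent diagonal entries, $z_{rr}=0$, $v_0$ is a nilpotent scalar, and
\begin{equation}\label{eqD}
\langle zy,y\rangle=v_0\,\mathsf q(y)+\sum_{i=1}^m v_i\,\mathsf q(z^iy)
\end{equation}
as quadratic forms in $y$. Give $z$ and $v_0$ weight $1$. Upper triangular similitudes act by conjugation, and this gives an action of $B$.

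Both sides of \eqref{eqD} involve only the monomials $y_jy_{i'}$ with $i\le j$. The coefficient on the left is $z_{ij}+z_{j'i'}$ if $j\neq i'$, and $z_{ii'}$ if $j=i'$. Successive substitution therefore expresses the $z_{ij}$ with $i+j\ge2r+1$ uniquely in terms of $v_0$ and the other entries. Modulo each power of the ideal generated by $v_0$ and the diagonal entries, this process terminates, by $T$-equivariance.

The free entries above the diagonal are, up to sign, coordinates $x_\gamma$. The diagonal solutions form $\cT$, with coordinates
\[
\tau_{\alpha_i}=z_{ii}-z_{i+1,i+1}\quad(i<r),\qquad \tau_{\alpha_r}=z_{r-1,r-1}-z_{r+1,r+1}.
\]
For $v_1=\dots=v_m=0$, equation \eqref{eqD} defines the Lie algebra of similitudes, and the condition $z_{rr}=0$ removes its center. This proves (i).

Let $\tau=0$ and $i<r$. The locus $x_{\alpha_i}=0$ consists of the solutions which strictly lower the standard flag with its members of dimension $i$ and $2r-i$ omitted. It is therefore stable under $P_{\alpha_i}$. We have $z_{r,r+1}=0$, since its $T$-weight is not a sum of positive roots. So the case of $\alpha_r$ follows by interchanging $y_r$ and $y_{r+1}$. This proves (ii).

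\subsection{}\label{bock}
The assertion on $\tau_\alpha$ in (iii) follows from (i). Now put $q=q_i$ and $v_i=\epsilon$ with $\epsilon^2=0$, and set the other parameters equal to $0$. In the case of \ref{formal}, let $V=\Lg$ and let $z\in\End V$ be the action of $t$. In both cases $\Ln$ is a direct summand of the $\Lambda$-module $\End V$, and $z$ is a $B$-equivariant function on $\LB$ of the form
\[
z=x+\epsilon\,w(x),
\]
with $w$ homogeneous of degree $q$. We claim that, for a suitable sign,

\smallskip
(a) \emph{$\psi(x)=x^q\pm p\,w(x)$ takes values in $\Ln$.}
\smallskip

In the case of \ref{formal}, $\ell(t)$ is primitive after $p$ is inverted. So $\ell(z)=z+\epsilon z^q/p$ takes values in $\Ln[1/p]$, and (a) follows. In the case of \ref{orth}, we have $\langle w(x)y,y\rangle=\mathsf q(x^iy)$ and $\langle x^{2i}y,y\rangle=2(-1)^i\mathsf q(x^iy)$, and (a) follows again.

Equivariance of $z$ gives $c(u,x)=\Ad(u)w(x)-w(\Ad(u)x)$. Since $x\mapsto x^q$ is equivariant,
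\[
\pm p\,c(u,x)=\Ad(u)\psi(x)-\psi(\Ad(u)x).
\]
As $[e,e]=0$, the symbol is $\pm[e,\psi(e)]/p$, where $\psi(e)\in\Ln_q$.

Suppose that the symbol lies in $[e,\Ln_q]$. Since $\ad e$ is injective on $\Ln_q$, we get $\psi(e)\in p\Ln_q$, so $e^q=0$ on $V\otimes k$. In type $E$ this contradicts \ref{reg}(b). In type $D$ it is impossible because $q<r$ and $e$ acts on a maximal isotropic subspace as one Jordan block. Now (iii) follows from \ref{reg}(a), and Proposition \ref{fam} is proved.

\section{Subregular Springer fibers and slices}\label{sec-slice}
In bad characteristic, orbit maps need not be separable. We therefore construct slices directly in $G\times^B\LB$, around the curves of Steinberg and Tits \cite{St2}.

\subsection{}\label{lines}
Let $Y$ be the part of $G\times^B\LB$ where $\tau=0$. It is smooth over $R$ of relative dimension $2N$. For $\alpha\in\Pi$, the function $x_\alpha$ is $B$-semi-invariant on $\{\tau=0\}$ and defines a divisor $E_\alpha\subset Y$. These divisors have simple normal crossings. For $\gamma=\sum n_\alpha\alpha$, put
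\[
E(\gamma)=\sum n_\alpha E_\alpha,\qquad x^\gamma=\prod x_\alpha^{n_\alpha}.
\]
The line bundle $\cO(E(\gamma))$ is associated with the character $\gamma$ of $B$.

By Proposition \ref{fam}(ii), $E_\alpha$ is a $\mathbb P^1$-bundle over $M_\alpha=G\times^{P_\alpha}\{\tau=0,\,x_\alpha=0\}$. We call its fibers \emph{$\alpha$-lines}. On these, $\cO(E(\gamma))$ has degree $-\langle\gamma,\alpha^\vee\rangle$. An $\alpha$-line is \emph{general} if it lies in no other $E_\beta$ and no point of it lies on two other $E_\beta$.

Let $\alpha,\beta\in\Pi$ be adjacent. On $\{x_\alpha=0\}$, the root subgroup of $-\alpha$ changes $x_\beta$ to $x_\beta\pm s\,x_{\alpha+\beta}$, since $T\times\Gm$-equivariance allows no nonlinear terms. So at a point of $E_\alpha\cap E_\beta$ the following conditions are equivalent: $x_{\alpha+\beta}\ne0$; the $\alpha$-line through the point is not in $E_\beta$; the $\beta$-line through it is not in $E_\alpha$. This open part of $E_\alpha\cap E_\beta$ maps isomorphically onto open subsets of both $M_\alpha$ and $M_\beta$.

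Let $\alpha_0$ be the branch node, or any node in type $A$. Let $M\subset M_{\alpha_0}$ be the set of general lines. If a $\beta$-line meets a general line of another type and $\beta$ has at most two neighbors, then it is itself general. Moving outwards from $\alpha_0$, we obtain open immersions $M\to M_\alpha$ for all $\alpha$. The corresponding lines sweep out an open subset $E$ of $\bigcup E_\alpha$. There is a morphism $E\to M$, and its fibers are trees of lines with dual graph $\Delta$.

\subsection{}\label{action}
Define $x^0\in\Ln$ as follows. For the neighbors $\beta$ of $\alpha_0$, the pairs $(x^0_\beta,x^0_{\beta+\alpha_0})$ are distinct members of $\{(1,0),(0,1),(1,1)\}$. For the other simple roots $\beta\ne\alpha_0$ we put $x^0_\beta=1$. All remaining coordinates are $0$. The $\alpha_0$-line through $[1,x^0]$ is general, so it gives a section $\sigma$ of $M$ over $R$.

Let $\lambda$ be the cocharacter with value $0$ on $\alpha_0$ and $1$ on the other simple roots. From now on, the action of $s\in\Gm$ on $G\times^B\LB$ is composed with left translation by $\lambda(s)^{-1}$. Then $\sigma$ is equivariant. Since $\lambda$ is central in the Levi subgroup of $P_{\alpha_0}$, we have:

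\smallskip
(a) \emph{for $v=0$, the line $\sigma$ is fixed pointwise, and the conormal bundle of $E_{\alpha_0}$ has weight $1$ along it.}
\smallskip

Over the big cell of $G/P_{\alpha_0}$, the scheme $M_{\alpha_0}$ is an affine space. Its coordinates $g_1,\dots,g_{2N-2}$, centered at $\sigma$, are homogeneous. We replace $M$ by a $\Gm$-stable affine neighborhood of $\sigma$ in this chart, and shrink $E$ accordingly.

\subsection{}\label{slice}
Let $\widehat Y$ be the completion of $Y$ along $E$.

\begin{lemma}\label{lift}
We have $H^i(\widehat Y,\cO)=0$ for $i>0$. Every homogeneous function on $E$ lifts to a homogeneous function on the completion of $G\times^B\LB$ along $E$.
\end{lemma}
\begin{proof}
Choose a chain $0=\gamma_0,\gamma_1,\dots,\theta$ passing through $\sum_{\alpha\in\Pi}\alpha$, in which the nonzero terms are roots and the differences are simple roots. Filter $\cO_{\widehat Y}$ by the ideals $\cO(-E(n\theta+\gamma_j))$, $n\ge0$. The ideal of $E$ is one of them.

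If $\gamma_{j+1}-\gamma_j=\alpha$, the corresponding quotient is a line bundle on a $\mathbb P^1$-bundle over $M$, of fiber degree $\langle n\theta+\gamma_j,\alpha^\vee\rangle\ge-1$. It has no higher cohomology. This gives the vanishing and the lifting to $\widehat Y$. The vanishing then allows us to lift order by order in $\tau$. At each step we keep the component of the required weight.
\end{proof}

Lift the $g_i$ in this way, and let $\cX$ be their common zero locus. We call $\cX\to\cT$ the \emph{subregular slice}. It is supported on the curve $\cC\subset E$ lying over $\sigma$.

The map $(g_i)$ is smooth on each component of $E$ and on each intersection of two components. Hence $\cX$ is a smooth formal family of surfaces over $\cT$, and for $\tau=0$ it meets $E$ transversally. For $v\in k^{m'}$, let $X_v$ be the fiber over the point $(v,\tau=0)$. Its support is a configuration of $(-2)$-curves $C_\alpha$ of type $\Delta$. By \ref{def}, $X_v$ is the minimal resolution of a rational double point of type $\Delta$.

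The filtration in Lemma \ref{lift} restricts to the slice. It shows:

\smallskip
(a) \emph{for $\tau=0$, the functions on $\cX\cap E(n\theta)$ form a finite free graded $R$-module. These modules commute with base change, and the transition maps are surjective.}

\section{The Kodaira--Spencer map}\label{sec-ks}
In this section $X=X_0$ and $Y_0=G_k\times^{B_k}\Ln_k$, where the subscript $k$ denotes reduction modulo $p$. Let $\kappa_\alpha$ and $\kappa_i$ be the Kodaira--Spencer classes of $\partial/\partial\tau_\alpha$ and $\partial/\partial v_i$. They have weights $-1$ and $d_i$.

\subsection{}
We begin with the surface $X$ itself.

\begin{lemma}\label{origin}
{\rm(i)} $X$ resolves $\Delta^0$. If $m>0$, then $H^0(X,\cO)$ is equivariantly isomorphic to $k[[\sx,\sy,\sz]]/(f_0)$.

{\rm(ii)} $X$ has no nonzero vector field of negative weight.

{\rm(iii)} $X$ has a symplectic form of weight $1$, and $H^1(X,\Theta_X)\to H^1(X,\Theta_{Y_0}|_X)$ is an isomorphism.
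\end{lemma}
\begin{proof}
(i) We may assume $m>0$. By \ref{action}(a), a nonzero function of weight $w$ vanishes to order exactly $w$ along $C_{\alpha_0}$. So $H^0(X,\cO)$ is the completion of a positively graded normal domain whose $\operatorname{Proj}$ is $C_{\alpha_0}$. By \cite{D}, this is the section ring of a $\mathbb Q$-divisor on $\mathbb P^1$. The divisor is determined, up to linear equivalence, by the star-shaped resolution graph and the three points where the arms meet the central curve. The same description applies to $k[\sx,\sy,\sz]/(f_0)$, and all triples of points of $\mathbb P^1$ are equivalent.

(ii) By \ref{action}(a), the leading term along $C_{\alpha_0}$ of a field of negative weight would be a nonzero section of the normal bundle $\cO(-2)$.

(iii) As $\Delta$ is simply laced, $\Ln\cong(\Lg/\Lb)^*$ as $B$-modules. Thus $Y_0=T^*(G/B)_k$, and its symplectic form $\omega$ has weight $1$. The restriction of $\omega$ to $E_\alpha$ is pulled back from $M_\alpha=T^*(G/P_\alpha)_k$. So the orthogonal of the tangent space to $E_\alpha$ is the tangent to the $\alpha$-line.

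The surface $X$ contains $C_\alpha$ and is transverse to $E_\alpha$. Hence $\omega|_X$ is nondegenerate. It follows that $\Theta_{Y_0}|_X$ is the direct sum of $\Theta_X$ and the normal bundle. The latter is trivial, and $H^1(X,\cO)=0$.
\end{proof}

\subsection{}
Let $\cV\subset\Theta_{Y_0}$ be the tangent bundle along the fibers over $G/B$. It is associated with the $B$-module $\Ln_k$. It has a filtration $\cV_{\ge j}$ by height, whose $j$-th quotient $\cV_j$ is the sum of the $\cO(E(\gamma))$ over the roots $\gamma$ of height $j$.

The bundle $\Theta_{Y_0}/\cV$ is a quotient of $\Lg\otimes\cO$, so it has no $H^1$ on $X$. By Lemma \ref{origin}(iii) we get a surjection $H^1(X,\cV)\to H^1(X,\Theta_X)$. Let $I^j$ be the image of $H^1(X,\cV_{\ge j})$.

\begin{proposition}\label{ks}
The graded space $\bigoplus_j I^j/I^{j+1}$ is isomorphic to $\Ln_k/[e,\Ln_k]$, and $I^j/I^{j+1}$ has weight $j-2$. The classes $\kappa_\alpha$ $(\alpha\in\Pi)$ and $\kappa_1,\dots,\kappa_{m'}$ are linearly independent in $H^1(X,\Theta_X)$.
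\end{proposition}
\begin{proof}
For a $B$-module $L$, a $1$-cocycle of $B$ with values in $k[\Ln]\otimes L$ gives a class in $H^1$ of the associated bundle on $Y_0$. In particular, $u_\alpha$ gives a class $\xi_\alpha\in H^1(X,\cO(E_\alpha))$. Its restriction to $C_\alpha$ is the class of the Euler sequence. The exact sequence
\[
0\to\cO_X\to\cO_X(E_\alpha)\to\cO_{C_\alpha}(-2)\to0
\]
shows that $\xi_\alpha$ is a basis of $H^1(X,\cO(E_\alpha))$.

If $\gamma$ and $\gamma+\alpha$ are positive roots, the cokernel of $x_\alpha:\cO_X(E(\gamma))\to\cO_X(E(\gamma+\alpha))$ is $\cO_{C_\alpha}(-1)$. So $x_\alpha$ is bijective on $H^1$. If $\alpha$ and $\beta$ are adjacent, the coboundary of $x_{\alpha+\beta}$ is $\pm(u_\alpha x_\beta-u_\beta x_\alpha)$. So $x_\beta\xi_\alpha=x_\alpha\xi_\beta$. The support of a root $\gamma$ is connected, and therefore
\[
\xi_\gamma=x^{\gamma-\alpha}\xi_\alpha
\]
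does not depend on the choice of $\alpha$ in the support. It is a basis of $H^1(X,\cO(E(\gamma)))$.

Using these bases we identify $H^1(X,\cV_j)$ with $\Ln_j\otimes k$. The class corresponding to $e_\gamma$ is represented by $u_\alpha x^{\gamma-\alpha}\partial/\partial x_\gamma$, which has weight $j-2$. By construction we have the following rule.

\smallskip
(a) \emph{Suppose that a cocycle with values in $\Ln_{\ge j}$ has component $\sum u_\alpha c_\alpha(x)$ in $\Ln_j$, which is $T$-equivariant and involves only simple coordinates. Then its image in $H^1(X,\cV_j)$ is $\sum c_\alpha(e)$.}
\smallskip

Since $H^2$ vanishes, $I^j/I^{j+1}$ is a quotient of $H^1(X,\cV_j)$. Let $j\ge2$ and $a=\sum a_\gamma e_\gamma\in\Ln_{j-1}\otimes k$. Consider the $T$-equivariant vector field $\tilde a(x)=\sum a_\gamma x^\gamma e_\gamma$ on $\Ln_k$. Its coboundary takes values in $\Ln_{\ge j}$, with leading component $[\sum u_\alpha e_\alpha,\tilde a(x)]$. By (a), its image in $H^1(X,\cV_j)$ is $[e,a]$. Its image in $H^1(X,\cV)$ is zero. We obtain a surjection
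\[
\Ln_k/[e,\Ln_k]\longrightarrow\bigoplus_j I^j/I^{j+1}.
\]
The source has dimension $r+m$ by \ref{reg}(a). So does the target, by Lemma \ref{origin}(i) and \ref{def}(a). Hence the map is bijective.

Consider a first order deformation as in \ref{symbol}. The Kodaira--Spencer class of the resulting deformation of $Y_0$ is, up to sign, the image of the class in $H^1(Y_0,\cV)$ defined by $c$. Its restriction to $X$ is the image of the class of the slice. By (a), the leading terms of $\kappa_\alpha$ and $\kappa_i$ are therefore the symbols, up to sign. These are independent by Proposition \ref{fam}(iii).
\end{proof}

\subsection{}\label{blow}
Let $m>0$. Since $H^1(X,\cO)=0$, a deformation of $X$ contracts to a deformation of the singularity. This gives a map $H^1(X,\Theta_X)\to T^1$. By \cite{Sch}, $T^1$ is a submodule of $H^1(X\setminus C,\Theta_X)$, and our map is restriction. In particular it is linear over $H^0(X,\cO)$. We claim:

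\smallskip
(a) \emph{a nonzero class of weight $d_i$ in $H^1(X,\Theta_X)$ maps to a nonzero multiple of $\mu_i$.}
\smallskip

The kernel of restriction is a quotient of $H^1_C(X,\Theta_X)$, which is dual to $H^1(X,\Omega^1_X\otimes\Omega^2_X)$. The symplectic form identifies the last space with $H^1(X,\Theta_X)$, with weights raised by $2$. By Proposition \ref{ks} these weights are positive. So the kernel has only negative weights, and (a) follows from \ref{rdp}(a).

\subsection{}\label{shear}
Suppose that $(\Delta,p)=(E_8,2)$. Then one parameter is still missing. Lift $\sy$ to a function of weight $6$ on $\cX$, using \ref{slice}(a) and then lifting in $\tau$. It vanishes on $\cC$, since $R$ has no elements of positive weight. Introduce a variable $v_4$ of weight $-13$. We replace $\cX\to\cT$ by the map $\cX\times\mathbb A^1\to\cT\times\mathbb A^1$ with components
\[
(v_1+v_4\sy^2,\ v_2,\ v_3,\ v_4,\ \tau),
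\]
and keep the notations $\cX$, $\cT$, $R$, $X_v$ for the new family.

Both $\sy^2$ and its differential vanish on $\cC$. So this is again a smooth graded family of surfaces supported on the same curves, and \ref{slice}(a) holds for it. For $v_4=0$ it is the old family. Its first order part in the direction $v_4$ is cut out by $v_1=-\epsilon\sy^2$, so $\kappa_4=-\sy^2\kappa_1$ at the origin. By \ref{blow}(a), this class maps to a nonzero multiple of $\sy^2\mu_1=\mu_4$. It has weight $13$, so it is independent of the other classes. Thus, for all $(\Delta,p)$:

\smallskip
(a) \emph{the classes $\kappa_\alpha$ $(\alpha\in\Pi)$ and $\kappa_1,\dots,\kappa_m$ form a basis of $H^1(X_0,\Theta_{X_0})$.}

\section{Semiuniversal deformations in all characteristics}\label{sec-main}
\subsection{}
We now have, for every $(\Delta,p)$, a family
\[
\cX\longrightarrow\cT=\Spf\Lambda[v_1,\dots,v_m][[\tau_\alpha:\alpha\in\Pi]].
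\]
Let $\varepsilon_1,\dots,\varepsilon_m$ be the standard basis of $k^m$.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(i)] For every $v\in k^m$, the completion of $\cX\to\cT$ at $(v,0)$ is a versal deformation of $X_v$ over $\Lambda$.
\item[(ii)] $X_0$ is the minimal resolution of $\Delta^0$, and the deformation in {\rm(i)} is semiuniversal for $v=0$.
\item[(iii)] For $1\le h\le m$, $X_{\varepsilon_h}$ is the minimal resolution of $\Delta^{m+1-h}$. Its semiuniversal deformation is the family over $\Lambda[[v_1,\dots,v_{h-1},\tau]]$ obtained by setting $v_h=1$ and $v_i=0$ for $i>h$.
\end{enumerate}
\end{theorem}

Parts (ii) and (iii) together cover all rational double points. Part (ii) is Lemma \ref{origin}(i) combined with \ref{shear}(a). We prove (i) in Subsection \ref{vers} and (iii) in Subsections \ref{eqn}--\ref{indep}.

\subsection{}\label{vers}
Restrict $\cX$ to $\tau=0$ and reduce modulo $p$. Let $\Theta$ be the relative tangent sheaf of this family over $k[v_1,\dots,v_m]$, and put $\cH=H^1(\Theta)$.

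Choose an effective divisor $Z$ supported on $\cC$ such that $-Z$ is ample on $\cC$. By Serre vanishing, $H^1(\Theta(-nZ)|_Z)=0$ for large $n$. So $\cH=H^1(\Theta|_{nZ})$ for large $n$, and $\cH$ is a finitely generated graded module. It commutes with base change because the fibers of $nZ$ have dimension $1$.

The classes $\kappa_\alpha,\kappa_i$ are defined as homogeneous elements of $\cH$. By \ref{shear}(a) they generate $\cH/(v)\cH$. All the $v_i$ have negative weight, so these classes generate $\cH$ by the graded Nakayama lemma. Hence the Kodaira--Spencer map is surjective at every $v$. This proves (i).

\subsection{}\label{eqn}
Fix $h$ and restrict further to the $v_h$-axis. Write $s=v_h$ and $d=d_h$. By \ref{slice}(a), we can lift $\sx,\sy,\sz$ to homogeneous functions on this family. By Nakayama's lemma they generate each of the algebras in \ref{slice}(a) over $k[s]$.

The function $f_0(\sx,\sy,\sz)$ is divisible by $s$. Modulo $s$, the quotient is a homogeneous polynomial in $\sx,\sy,\sz$. Repeating this, we get a relation
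\[
f=f_0+sf_1+s^2f_2+\cdots=0,\qquad f_j\text{ of weight }w_0+jd.
\]
The process converges because the weights in each module of \ref{slice}(a) are bounded above.

For $s=1$ we obtain a surjection $k[[\sx,\sy,\sz]]/(f)\to H^0(X_{\varepsilon_h},\cO)$. The source is a domain, since $f_0$ is irreducible, and both rings have dimension $2$. So the map is an isomorphism. The class of $f_1$ in $T^1$ is, up to sign, the image of $\kappa_h$. By \ref{blow}(a) it is a nonzero multiple of $\mu_h$.

\subsection{}
Work order by order in $s$. By homogeneous substitutions and multiplication by units, we can remove from each $f_j$, $j\ge1$, any element of $(f_0,\partial f_0)$ of the same weight. By \ref{rdp}(a), the singularity resolved by $X_{\varepsilon_h}$ is then
\[
f=f_0+\sum_i a_i\mu_i=0,\qquad a_h\ne0,\quad a_i=0\text{ unless }d_h\mid d_i.
\]
We show that this is $\Delta^{m+1-h}$.

In type $D$ we have $f=f_0+a(\sy)\mu_h$ with $a(0)\ne0$. Let $\rho\in k[[\sy]]$ be a unit. Multiply each variable by $\rho$ raised to the weight of that variable, and divide the equation by $\rho^{w_0}$. This replaces $a(\sy)$ by $\rho^{2h-1}a(\rho^2\sy)$. Since $2h-1$ is odd, Hensel's lemma gives a $\rho$ for which this equals $1$.

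In type $E$, suppose that $h\ge2$ or $m=1$. Then $d_h$ divides no other $d_i$, and we can rescale $a_h$ to $1$.

There remain the cases $h=1$ and $(\Delta,p)=(E_7,2),(E_8,2),(E_8,3)$. Modulo $(\sx^p,\sy^p,\sz^p)$, and for any values of the $a_i$, we have
\[
f^{p-1}\equiv a_1\sx\sy\sz\quad(p=2),\qquad f^{p-1}\equiv2a_1\sx^2\sy^2\sz^2\quad(p=3).
\]
By Fedder's criterion \cite{F}, the singularity is $F$-pure if and only if $a_1\ne0$. So our singularity is $F$-pure, and $\Delta^m$ is the only $F$-pure member of Artin's list of type $\Delta$. This proves the first assertion of (iii).

\subsection{}\label{indep}
Let $\cH$ now denote $H^1(\Theta)$ for the family over $k[s]$. Consider the exact sequence
\[
0\to\Theta\xrightarrow{\ s\ }\Theta\to\Theta_{X_0}\to0.
\]
Its connecting map sends $H^0(X_0,\Theta_{X_0})$ onto the kernel of $s$ in $\cH$, and it raises weights by $d$. By Lemma \ref{origin}(ii), $s$ is therefore injective on elements of $\cH$ of weight $<d$.

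The classes $\kappa_\alpha$ $(\alpha\in\Pi)$ and $\kappa_1,\dots,\kappa_{h-1}$ have weight $<d$, and so do their multiples by powers of $s$. Suppose that there is a nontrivial homogeneous relation among them over $k[s]$. We may divide it by $s$ until it is nontrivial modulo $s$, and this contradicts \ref{shear}(a). So these classes are independent over $k[s]$.

Graded modules over $k[s,s^{-1}]$ are free. Hence the classes remain independent in $H^1(X_{\varepsilon_h},\Theta)$. By \ref{def}(a), this space has dimension $r+h-1$, so they form a basis. Theorem \ref{main} is proved.

\subsection{}
In the case of \ref{formal}, set $v_h=1$ and $v_i=0$ for $i>h$. The resulting formal group over $\Lambda[[v_1,\dots,v_{h-1}]]$ is the universal deformation of a formal group of height $h$ \cite{LT,Ha}. Theorem \ref{main}(iii) thus gives:

\begin{corollary}\label{LT}
Let $\Delta$ be of type $E$ and $1\le h\le\min(m,3)$. Let $F$ be the universal deformation of the one-dimensional formal group of height $h$ over $k$, and let $H$ be its Cartier dual. Then the subregular slice of
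\[
G\times^B\Hom(H,B)\longrightarrow\Hom(Q,F)
\]
is the semiuniversal deformation over $W(k)$ of the minimal resolution of $\Delta^{m+1-h}$.
\end{corollary}

\subsection{}\label{res}
We recall how this relates to the singularity itself. Let $\mathrm{Def}$ be the base of its semiuniversal deformation over $\Lambda$. Its relative dimension is the Tjurina number. Let $\mathrm{Res}\to\mathrm{Def}$ be Artin's space of simultaneous resolutions, completed at its closed point. By \cite{A2} and \cite[\S2]{SB2}:

\smallskip
(a) \emph{$\mathrm{Res}$ is formally smooth over $\Lambda$ and finite of degree $|W|$ over $\mathrm{Def}$, and it carries a versal deformation of the minimal resolution.}
\smallskip

It follows that, for every rational double point, Artin's simultaneous resolution is the product of a formal affine space with the family in Theorem \ref{main}(ii) or (iii).

\section{The unipotent variety in bad characteristic}\label{sec-group}
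Let $G'$ be the simply connected cover of $G$, with maximal torus $T'$ and Borel subgroup $B'$. Let $\chi:G'\to T'/W\cong\mathbb A^r_\Lambda$ be Steinberg's map. The bad primes not dividing the order of the center of $G'$ are
\begin{equation}\label{five}
(\Delta,p)=(E_6,2),\ (E_7,3),\ (E_8,2),\ (E_8,3),\ (E_8,5).
\end{equation}
By the tables in \cite{A3}, $\Delta^m$ has Tjurina number $r$ in these cases. For the other bad primes, every $\Delta^c$ has Tjurina number $>r$, so no family over $T'/W$ can be versal.

\begin{theorem}\label{group}
In the cases \eqref{five}, let $u\in G'(k)$ be subregular unipotent. There is a formal slice $\Sigma\subset G'$ through $u$, transverse to the class of $u$, such that $\chi|_\Sigma$ is the semiuniversal deformation of $\Delta^m$ over $W(k)$.
\end{theorem}
\begin{proof}
Apply Corollary \ref{LT} with $h=1$. We may take $F(s,t)=s+t+st$. Then $1+t$ is a point of $H$. Evaluation at this point identifies $\Hom(H,B)$ with the completion of $B$ along $U$, as one sees on the tower of \ref{formal}. The isogeny $G'\to G$ is \'etale. So our family is the completion of $G'\times^{B'}B'\to T'$ over the identity of $T'$.

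Let $Y_1$ be its fiber over $1\in T'(k)$, and let $X\subset Y_1$ be the slice, with exceptional curve $C$. We use the following results of Steinberg \cite{St1,St2,St3}. The map $\chi$ is flat. Its fiber through $1\in G'(k)$ is the unipotent variety $\mathcal U$, which is normal. The Springer map $Y_1\to\mathcal U$ is birational, and any two points of one of its fibers are joined by a chain of $\alpha$-lines in that fiber.

An $\alpha$-line meeting $C$ is a component of $C$. So $C$ is a whole Springer fiber. It has dimension $1$, so its image is subregular, and we may assume that this image is $u$.

By the theorem on formal functions, $\widehat\cO_{\mathcal U,u}$ is the ring of functions on the completion of $Y_1$ along $C$. It therefore contains the equations $g_i$ of $X$. The structure sheaf of this completion has no higher cohomology, by the proof of Lemma \ref{lift}. The Koszul complex then shows that the $g_i$ form a regular sequence in $\widehat\cO_{\mathcal U,u}$, with quotient $H^0(X,\cO)$.

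Lift the $g_i$ to $\widehat\cO_{G',u}$, and let $\Sigma$ be their zero locus. The $g_i$ are coordinates on the fiber of $M$, which maps into the class of $u$, and this class has dimension $2N-2$. So $\Sigma$ is smooth and transverse to the class. Since the $g_i$ form a regular sequence on the fiber of $\chi$, the map $\chi|_\Sigma$ is a flat deformation of $\Delta^m$. It is induced by a map $\phi:\widehat{T'/W}\to\mathrm{Def}$.

The inverse image of $\Sigma$ in $G'\times^{B'}B'$ is a simultaneous resolution over $\widehat{T'}$. It gives a map $\tilde\phi:\widehat{T'}\to\mathrm{Res}$ lying over $\phi$. This family differs from that of Corollary \ref{LT} only in the choice of lifts of the $g_i$. By \ref{def}(a),
\[
H^1(X,\Theta_X)\cong\bigoplus_{\alpha\in\Pi}H^1(C_\alpha,\cO(E_\alpha)),
\]
and this isomorphism factors through $H^1(X,\Theta_{Y_1}|_X)$. So the Kodaira--Spencer map does not depend on the lifts, and it is bijective.

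Thus $\tilde\phi$ is injective on tangent spaces. Its source and target are formally smooth over $\Lambda$ of relative dimension $r$, so it is an isomorphism. Both $\widehat{T'}\to\widehat{T'/W}$ and, by \ref{res}(a), $\mathrm{Res}\to\mathrm{Def}$ are finite of degree $|W|$. Hence $\phi$ is finite of degree $1$. Since $\mathrm{Def}$ is regular, $\phi$ is an isomorphism.
\end{proof}

\begin{thebibliography}{LMM}
\bibitem[A1]{A1} M. Artin, Algebraization of formal moduli II. Existence of modifications. Ann. of Math. (2) 91 (1970), 88--135.
\bibitem[A2]{A2} M. Artin, Algebraic construction of Brieskorn's resolutions. J. Algebra 29 (1974), 330--348.
\bibitem[A3]{A3} M. Artin, Coverings of the rational double points in characteristic $p$. Complex analysis and algebraic geometry, 11--22, Iwanami Shoten, Tokyo, 1977.
\bibitem[B]{B} E. Brieskorn, Singular elements of semi-simple algebraic groups. Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 2, 279--284.
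\bibitem[D]{D} M. Demazure, Anneaux gradu\'es normaux. Introduction \`a la th\'eorie des singularit\'es II, Travaux en Cours 37, Hermann, Paris, 1988.
\bibitem[DH]{DH} U. Derenthal and N. Hoffmann, Degeneration of torsors over families of del Pezzo surfaces. Mosc. Math. J. 21 (2021).
\bibitem[F]{F} R. Fedder, $F$-purity and rational singularity. Trans. Amer. Math. Soc. 278 (1983), 461--480.
\bibitem[GS]{GS} I. Grojnowski and N. I. Shepherd-Barron, Del Pezzo surfaces as Springer fibres for exceptional groups. arXiv:1507.01872.
\bibitem[Ha]{Ha} M. Hazewinkel, Formal groups and applications. Academic Press, New York, 1978.
\bibitem[Hi]{Hi} M. Hirokado, Further evaluation of Wahl vanishing theorems for surface singularities in characteristic $p$. Michigan Math. J. 68 (2019); arXiv:1707.04971.
\bibitem[K]{K} J. Kountouridis, Monodromy of rational singularities on surfaces in mixed characteristic. arXiv:2312.09175.
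\bibitem[LMM]{LMM} C. Liedtke, G. Martin and Y. Matsumoto, Torsors over the rational double points in characteristic $p$. arXiv:2110.03650.
\bibitem[LT]{LT} J. Lubin and J. Tate, Formal moduli for one-parameter formal Lie groups. Bull. Soc. Math. France 94 (1966), 49--59.
\bibitem[M]{M} Y. Matsumoto, Inseparable maps on $W_n$-valued local cohomology groups of non-taut rational double points and the height of K3 surfaces. J. Commut. Algebra 15 (2023).
\bibitem[MRT]{MRT} T. Moulinos, M. Robalo and B. To\"en, A universal Hochschild--Kostant--Rosenberg theorem. Geom. Topol. 26 (2022).
\bibitem[Sc]{Sc} T. Schedler, Zeroth Hochschild homology of preprojective algebras over the integers. Adv. Math. 299 (2016).
\bibitem[Sch]{Sch} M. Schlessinger, Rigidity of quotient singularities. Invent. Math. 14 (1971), 17--26.
\bibitem[SB1]{SB1} N. I. Shepherd-Barron, On simple groups and simple singularities. Israel J. Math. 123 (2001), 179--188.
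\bibitem[SB2]{SB2} N. I. Shepherd-Barron, Weyl group covers for Brieskorn's resolutions in all characteristics and the integral cohomology of $G/P$. Michigan Math. J. 70 (2021); arXiv:1711.10439.
\bibitem[Sl]{Sl} P. Slodowy, Simple singularities and simple algebraic groups. Lecture Notes in Mathematics 815, Springer, 1980.
\bibitem[Sp]{Sp} T. A. Springer, Some arithmetical results on semi-simple Lie algebras. Publ. Math. IH\'ES 30 (1966), 115--141.
\bibitem[St1]{St1} R. Steinberg, Regular elements of semisimple algebraic groups. Publ. Math. IH\'ES 25 (1965), 49--80.
\bibitem[St2]{St2} R. Steinberg, Conjugacy classes in algebraic groups. Lecture Notes in Mathematics 366, Springer, 1974.
\bibitem[St3]{St3} R. Steinberg, On the desingularization of the unipotent variety. Invent. Math. 36 (1976), 209--224.
\bibitem[X]{X} T. Xue, Nilpotent coadjoint orbits in small characteristic. arXiv:1112.2399.
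\end{thebibliography}
\end{document}
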